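\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\KN}[1]{|\!|\!|#1|\!|\!|_{KN}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Sharp norms of theta lifts]{Sharp $L^p$ and Kakeya-Nikodym norms of theta lifts to $\mathrm{U}(n,1)$ and $\mathrm{O}(n,1)$}
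\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the exact growth exponent of every $L^p$ norm, and of the Kakeya-Nikodym norm, for an infinite family of Hecke-Maass forms on compact real or complex hyperbolic manifolds of large real dimension $d$. The forms are theta lifts. Their $L^p$ norms are $\lambda^{o(1)}$ up to $p=2d/(d-2)$, which lies beyond Sogge's critical exponent, and are $\lambda^{(d-2)/2-d/p+o(1)}$ from there on. Their Kakeya-Nikodym norm is $\lambda^{-3/4+o(1)}$, independently of $d$.
\end{abstract}

\maketitle

\section{Introduction}

Consider an $L^2$-normalized Laplace eigenfunction $\psi$ of frequency $\lambda$ on a closed Riemannian manifold of dimension $d$. Sogge \cite{So} proved that for $2\le p\le\infty$,
\begin{equation}\label{eq:Sogge}
\|\psi\|_p\ll\lambda^{\delta(p,d)},\qquad \delta(p,d)=\max\Big\{\frac{d-1}{4}-\frac{d-1}{2p},\ \frac{d-1}{2}-\frac dp\Big\}.
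\end{equation}
The two expressions agree at the critical exponent $p_c=2(d+1)/(d-1)$. Below $p_c$, the obstacle to improving \eqref{eq:Sogge} is concentration along geodesics \cite{BS17,GWX,Qi}. If $T_r(\gamma)$ is the $r$-neighborhood of a unit geodesic segment $\gamma$, this concentration is measured by the Kakeya-Nikodym norm
\[
\KN{\psi}=\sup_\gamma\|\psi\|_{L^2(T_{\lambda^{-1/2}}(\gamma))}.
\]
It is at most $1$, and would have size $\lambda^{-(d-1)/4}$ if the mass of $\psi$ were evenly spread. On a general negatively curved manifold, the known improvements of these upper bounds are logarithmic \cite{BS18,BS19}.

For Hecke-Maass forms, the amplification method of Iwaniec and Sarnak \cite{IS} saves small powers of $\lambda$. Marshall \cite{Ma} obtained such a saving for $\KN{\psi}$ on arithmetic surfaces. Hou did so on hyperbolic $3$-manifolds \cite{H1}, and proved $\KN{\psi}\ll\lambda^{-1/28+\epsilon}$ on compact quotients of $\mathrm U(2,1)$ \cite{H2}. Hou and Huang \cite{HH} treated the critical exponent on surfaces. These results leave the true size of the norms open. The optimal bound $\lambda^\epsilon$ is known for $L^4$ norms on certain noncompact surfaces, by Luo \cite{Luo} and Ki \cite{Ki}, but there $p_c=6$.

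In the other direction, Rudnick and Sarnak \cite{RS} discovered that theta lifts can have large values. After work of Donnelly \cite{Do}, Brumley and Marshall \cite{BM} showed that some theta lifts to real hyperbolic manifolds of odd dimension have $\|\psi\|_\infty\gg\lambda^{(d-2)/2-\epsilon}$. Sup norms of related lifts on noncompact manifolds are studied in \cite{MNP}.

In this paper we determine all of these exponents for a family of theta lifts. Let $X$ be a compact congruence manifold attached to a quadratic or Hermitian form, which is either real hyperbolic of odd dimension at least $23$, or complex hyperbolic of complex dimension at least $15$. Its real dimension is $d$. Any such form is allowed, and the level is fixed but sufficiently deep. In \S\ref{sec:lifts} we attach a Hecke-Maass form on $X$ to each member of an infinite family $\cF$ of cuspidal representations of $\GL(2)$.

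\begin{theorem}\label{thm:Lp}
Let $\psi$ be the $L^2$-normalized Hecke-Maass form attached to any member of $\cF$, and let $\lambda$ be its spectral parameter. For $2\le p\le\infty$ and $\epsilon>0$,
\[
\lambda^{\sigma(p)-\epsilon}\ll\|\psi\|_p\ll\lambda^{\sigma(p)+\epsilon},\qquad \sigma(p)=\max\Big\{0,\ \frac{d-2}{2}-\frac dp\Big\}.
\]
\end{theorem}

\begin{theorem}\label{thm:KN}
For the same forms and $\lambda^{-1}\le r\le\lambda^{-1/2}$,
\[
r\lambda^{-1-\epsilon}\ll\sup_\gamma\int_{T_r(\gamma)}|\psi|^2\ll r\lambda^{-1+\epsilon}.
\]
In particular $\KN{\psi}=\lambda^{-3/4+o(1)}$.
\end{theorem}

The exponent $\sigma(p)$ vanishes up to $p_*=2d/(d-2)$, which exceeds $p_c$. Together with H\"older's inequality this gives the following.

\begin{corollary}
These forms satisfy $\|\psi\|_p\ll\lambda^\epsilon$ throughout the range $2\le p\le p_c$, and $\|\psi\|_1\gg\lambda^{-\epsilon}$.
\end{corollary}

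We know of no earlier published sequence of eigenfunctions on a compact negatively curved manifold with an optimal bound at $p_c$. The function $\sigma(p)$ is the one conjectured by Bourgain \cite{Bo} for eigenfunctions on the square torus, where the range $p\le p_c$ is a theorem of Bourgain and Demeter \cite{BD}. Theorem \ref{thm:Lp} does not follow from Theorem \ref{thm:KN} by Kakeya-Nikodym inequalities: at $p=2(d+2)/d$, the sharp inequality of \cite{Qi} gives only $\lambda^{(d-4)/(2d+4)+\epsilon}$.

The main content of both theorems is in the upper bounds. In the real case, lower bounds of this size for some forms can be deduced from \cite{BM}. Our family is sparse and the dimension must be large, so we prove no new upper bound for general Hecke-Maass forms, or on $\mathrm U(2,1)$. It seems reasonable to ask whether the same upper bounds hold for all Hecke-Maass forms on $X$.

\subsection{Outline of the paper}
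We do not use amplification. The lifts are defined in \S\ref{sec:notation}, using a vector of weight about $\lambda^2$ on $\GL(2)$. In \S\ref{sec:main} we cut the theta integral into pieces according to the height $Y$ in the cusp. After its mean is removed, the piece at height $Y$ has second moment $O(\lambda^\epsilon Y^{-1})$ and fourth moment $O(\lambda^\epsilon Y^{(d-4)/2})$. These two bounds balance exactly at $p_*$. They are proved in \S\ref{sec:Whittaker} and \S\ref{sec:fourth}. In \S\ref{sec:points} we describe $\psi$ near rational points, which gives the remaining estimates.

The main tool is Proposition \ref{prop:moment}, a fourth moment inequality for theta series drawn from the Siegel-Weil formula. It is in the spirit of Rogers' moment formulas \cite{Ro}. Its shape was suggested by global hypercontractivity \cite{KLLM}, and the linear algebra in its proof by the classification of stabilizer states in quantum information. The computation of $\|\psi\|_2$ is a case of the Rallis inner product formula in the stable range, as in \cite{Li}. The lower bounds use the relation between point values and Fourier coefficients from \cite{RS}.

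\section{Notation}\label{sec:notation}

Implied constants may depend on the data fixed in this section, on a small $\epsilon>0$ and on a large $A>0$, but not on the member of $\cF$. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Hyperbolic manifolds}
Fix a totally real field $F\neq\mathbb Q$, with adele ring $\BA$, and a real place $v_0$. Let $E$ be $F$ or a totally imaginary quadratic extension of $F$, and put $\nu=[E:F]$. Let $V$ be a Hermitian space of dimension $n+1$ over $E$ (a quadratic space if $\nu=1$), with $Q(x)=\langle x,x\rangle$. We require signature $(n,1)$ at $v_0$ and $(n+1,0)$ at the other real places. We assume that $n\ge23$ is odd if $\nu=1$, and that $n\ge15$ if $\nu=2$. Thus
\begin{equation}\label{eq:dim}
d=\nu n\ge16+7\nu .
\end{equation}

Identify $V_{v_0}$ with $\BR^d\times\BR^\nu$ so that $Q=|x_+|^2-|x_-|^2$. For $x\in V(\BA)$ we write $(x_+,x_-)$ for its component at $v_0$, $x'$ for its components at the other real places, and $x_f$ for its finite part. For $D\in\BA$ we similarly write $D_0$ and $D'$.

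Let $H$ be the isometry group of $V$. The space $[H]=H(F)\backslash H(\BA)$ is compact, and we give it volume one. Let $K_\infty$ be the maximal compact subgroup at infinity that preserves $|x_-|$. For a small compact open subgroup $K_f$, put $X=[H]/K_\infty K_f$. This is a finite union of compact quotients of the space $\BH$ of negative $E_{v_0}$-lines in $V_{v_0}$. If $o$ is the line $x_+=0$ and $z_x$ is the line through a negative vector $x$, the metric is normalized by $\cosh\dist(o,z_x)=|x_-|/|Q(x)|^{1/2}$.

A Hecke-Maass form with spectral parameter $\lambda$ is an eigenfunction of the Hecke algebras at almost all places which satisfies $\Delta\psi+(\rho^2+\lambda^2)\psi=0$, where $\rho=(d+\nu-2)/2$. The usual asymptotics for the spherical function $\varphi_\lambda$ give
\begin{equation}\label{eq:spherical}
\varphi_\lambda(r)\ll(1+\lambda r)^{-(d-1)/2}\quad(r\le1),\qquad \int_{B(o,r)}\varphi_\lambda^2\gg r\lambda^{1-d}\quad(\lambda^{-1}\le r\le1).
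\end{equation}

\subsection{The Siegel-Weil formula}
Let $W=E^2$ be the split skew-Hermitian plane, and let $G_j$ be the isometry group of $W^j=W_1\oplus\dots\oplus W_j$, acting on the right. So $G=G_1$ is $\SL_2$ or $\mathrm U(1,1)$. Its Borel subgroup $B$ is generated by the elements $m(a)=\operatorname{diag}(a,\bar a^{-1})$ and the group $U$ of elements $u(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$.

Let $\omega$ be the Weil representation of $G_j(\BA)$ on $\cS(V(\BA)^j)$ for the standard additive character $e(\cdot)$; see \cite{Ku}. For $j=1$,
\[
\omega(u(b))\Phi(x)=e(bQ(x))\Phi(x),\qquad \omega(m(a))\Phi(x)=\chi(a)|a|_E^{(n+1)/2}\Phi(ax),
\]
where $\chi$ is a fixed unitary Hecke character of $E$. Put $\theta(\Psi)(h)=\sum_{x\in V^j}\Psi(h^{-1}x)$.

Every Lagrangian subspace of $W^j$ has the form $\Lambda=\Lambda_0\gamma$ with $\gamma\in G_j(F)$ and $\Lambda_0=(0\oplus E)^j$. The functional $\delta_\Lambda(\Psi)=\omega(\gamma)\Psi(0)$ depends only on $\Lambda$. When $n+1>2j+2$, and so for $j\le4$, the Siegel-Weil formula \cite{We,Ic} states that
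\begin{equation}\label{eq:SW}
\int_{[H]}\theta(\Psi)\,dh=\sum_\Lambda\delta_\Lambda(\Psi),
\end{equation}
and that the sum converges absolutely. For $j=1$ it reads
\begin{equation}\label{eq:SW1}
\int_{[H]}\sum_{x\ne0}\Psi(h^{-1}x)\,dh=\sum_{b\in F}\int_{V(\BA)}\Psi(x)e(bQ(x))\,dx.
\end{equation}

Let $a(y)$ be $m(y^{1/2})$ placed at $v_0$. On $B(F)\backslash G(\BA)$ we use the coordinates and measure
\[
g=u(b)a(y)s,\qquad dg=db\,ds\,dy/y^2,\qquad b\in F\backslash\BA,\quad y=y(g)>0,\quad s\in\cC.
\]
Here $\cC$ is the bounded set of products $m(a)k$, with $a$ in a bounded fundamental domain for the norm one idele classes of $E$ and $k$ in the standard maximal compact subgroup. By reduction theory there is $c_0>0$ with $\max_{\gamma\in G(F)}y(\gamma g)\ge c_0$ for all $g$, and $y(g)y(\gamma g)\ll1$ for $\gamma\notin B(F)$.

\subsection{Theta lifts}\label{sec:lifts}
Fix an ideal $\mathfrak n$. Let $\cF$ be the set of non-dihedral cuspidal representations $\tau$ of $\GL_2(\BA)$, of conductor dividing $\mathfrak n$ and central character $\chi|_{\BA^\times}$, such that
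\begin{itemize}
\item $\tau_v$ is the discrete series of weight $(d+\nu)/2$ at every real $v\neq v_0$;
\item $\tau_{v_0}$ is a principal series with Casimir eigenvalue $(1+\lambda^2)/4$, where $\lambda$ is sufficiently large.
\end{itemize}
We take $\mathfrak n$ divisible enough that $\cF$ is infinite. This is possible because Weyl's law on a Shimura curve and the Jacquet-Langlands correspondence give $\gg T^2$ representations with $\lambda\le T$, of which $O(T)$ are dihedral.

Fix $D^*\in F$ which is negative at $v_0$ and positive at the other real places. Fix a large finite set $S$ of finite places, outside which all of our data are unramified. Put $N=\lceil C_0\lambda^2\rceil$, with $C_0$ a large constant. We define a unit vector $\phi=\bigotimes\phi_v\in\cS(V(\BA))$ as follows.
\begin{itemize}
\item $\phi_{v_0}$ is proportional to $\exp(-2\pi|x_+|^2)\ell_N(x_-)$. Here $\ell_N\in L^2(\BR^\nu)$ is the unit vector proportional to $L_N^{(\nu/2-1)}(4\pi|z|^2)\exp(-2\pi|z|^2)$, the radial Hermite function of degree $2N$. The $\mathrm{SO}(2)$-weight of $\phi_{v_0}$ is $\kappa=(d-\nu)/2-2N$.
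\item At the other real places $\phi_v$ is proportional to $\exp(-2\pi Q)$, of weight $(d+\nu)/2$.
\item At finite $v\notin S$ it is the characteristic function of a self-dual lattice.
\item At $v\in S$ we require $\langle\omega(g)\phi_v,\phi_v\rangle$ to be the characteristic function of a fixed, sufficiently small principal congruence subgroup $J_v$ of $G(F_v)$.
\end{itemize}
The last choice is possible because $V_v$ is the sum of two hyperbolic planes and a space $V_v^0$. In the mixed model $\cS(M_2(E_v))\otimes\cS(V_v^0)$, the group $G(F_v)$ acts on the first factor by right translation, up to a character. Take the characteristic function of a small principal congruence subgroup of $\GL_2(E_v)$, tensored with a $J_v$-fixed vector. We take for $K_f$ any small compact open subgroup that fixes the finite part of $\phi$.

For $\tau\in\cF$ let $f_0\in\tau$ have Whittaker function $\bigotimes W_v$, chosen as follows. At real places, $W_v$ has the same weight as $\phi_v$ and $\int|W_v(\operatorname{diag}(u,1))|^2du/|u|=1$. At finite places, $W_v$ is the diagonal translate of the new vector for which $W_v(\operatorname{diag}(u,1))$ is supported on $D^*\mathcal O_v$ and equals $1$ at $u=D^*$. Define a cusp form $f$ on $G(\BA)$ by $f(zg)=\chi(z)f_0(g)$ for $z\in\BA_E^\times$ and $g\in\GL_2(\BA)$. We take the $J_v$ small enough to fix every such $f$. Finally, with $[G]=G(F)\backslash G(\BA)$, put
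\[
\Theta f_1=\int_{[G]}\overline{f_1(g)}\,\theta(\omega(g)\phi)\,dg,\qquad \psi=\lambda\,\Theta f .
\]

The Weil representation matches the unramified Hecke algebras of the two groups \cite{Ho,MVW}. On functions invariant under the center of $H(F_{v_0})$, it also matches their Casimir operators, with the eigenvalue $(1+\mu^2)/4$ on $\SL_2(\BR)$ corresponding to the spectral parameter $\mu$ on $\BH$ \cite{Pr}. Hence $\psi$ is a Hecke-Maass form on $X$ with spectral parameter $\lambda$. The theorems concern $\psi/\|\psi\|_2$. We shall see that $\|\psi\|_2=\lambda^{o(1)}$, so we work with $\psi$ itself from now on.

\section{Fourth moments and main theorems}\label{sec:main}

\subsection{A fourth moment inequality}
Write $\theta^0(\Phi)$ for $\theta(\Phi)$ minus its mean over $[H]$. For $\Phi\in\cS(V(\BA))$ and $x\in V(\BA)$ with $Q(x)\in F$, put
\[
\Phi^\natural(x)=\sum_{\gamma\in U(F)\backslash G(F)}\omega(\gamma)\Phi(x).
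\]
This is unchanged when $x$ is multiplied by an element of $E^\times$. Define
\begin{align*}
\cD(\Phi)&=\int_{[H]}\sum_{x\in(V\smallsetminus0)/E^\times}|\Phi^\natural(h^{-1}x)|^4\,dh,\\
\cB(\Phi)&=\max_{\Phi_i\in\{\Phi,\overline\Phi\}}\ \sum_{\gamma\in G_2(F)}\big|\langle\omega(\gamma)(\Phi_1\otimes\Phi_2),\Phi_3\otimes\Phi_4\rangle\big|.
\end{align*}

\begin{proposition}\label{prop:moment}
For $\Phi_1,\Phi_2\in\cS(V(\BA))$ we have
\begin{equation}\label{eq:second}
\langle\theta^0(\Phi_1),\theta^0(\Phi_2)\rangle=\sum_{\gamma\in G(F)}\langle\omega(\gamma)\Phi_1,\Phi_2\rangle.
\end{equation}
If $\cD(\Phi)$ remains finite when the terms of $\Phi^\natural$ are replaced by their absolute values, then
\begin{equation}\label{eq:fourth}
\|\theta^0(\Phi)\|_4^4\le3\cB(\Phi)+\cD(\Phi).
\end{equation}
\end{proposition}

\begin{proof}
Call a Lagrangian $\Lambda\subset W^j$ \emph{reduced} if $\Lambda\cap W_i=0$ for all $i$. If $\Lambda\cap W_i\neq0$, then $\Lambda$ is the sum of this line and a Lagrangian in the other factors, and $\delta_\Lambda$ is the corresponding tensor product. So \eqref{eq:SW} and inclusion-exclusion give
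\begin{equation}\label{eq:reduced}
\int_{[H]}\prod_{i=1}^j\theta^0(\Phi_i)\,dh=\sum_{\Lambda\text{ reduced}}\delta_\Lambda(\Phi_1\otimes\dots\otimes\Phi_j).
\end{equation}
A linear change of variables followed by one partial Fourier transform shows that the functional $\Psi\mapsto\int_{V(\BA)}\Psi(x,\dots,x)\,dx$ belongs to the Lagrangian
\[
\Lambda_j^*=\Big\{((a,b_1),\dots,(a,b_j)):\ a,b_i\in E,\ \textstyle\sum b_i=0\Big\}.
\]
A reduced Lagrangian in $W^2$ is the graph of an anti-isometry, so it equals $\Lambda_2^*(\gamma,1)$ for a unique $\gamma\in G(F)$. This proves \eqref{eq:second}.

Now take $j=4$ and $(\Phi_i)=(\Phi,\Phi,\overline\Phi,\overline\Phi)$. For reduced $\Lambda$ and $i=2,3,4$, put $d_i=\dim\Lambda\cap(W_1\oplus W_i)$. If $d_2=0$, then $\Lambda$ is the graph of an anti-isometry between $W_1\oplus W_2$ and $W_3\oplus W_4$. As before, these graphs form one free orbit of $G_2(F)$, and the sum of the absolute values of their terms is at most $\cB(\Phi)$. The same holds for $d_3=0$ and for $d_4=0$. If some $d_i=2$, then $\Lambda$ is the sum of Lagrangians in two pairs of factors, and the other two dimensions vanish. It remains to treat the case $d_2=d_3=d_4=1$.

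In this case choose nonzero vectors $w_1^{(i)}-w_i\in\Lambda$ with $w_1^{(i)}\in W_1$ and $w_i\in W_i$. All six components are nonzero, since $\Lambda$ is reduced. The three vectors $w_1^{(i)}$ are pairwise orthogonal in a nondegenerate plane, so they are proportional and isotropic. Scale them to a common vector $w_1$. Then each $w_i$ is isotropic, and the tuple $(w_1,\dots,w_4)$ is determined by $\Lambda$ up to a common scalar.

Write $w_i=(0,1)\gamma_i$ with $\gamma_i\in U(F)\backslash G(F)$, and choose representatives. The translate of $\Lambda$ by $(\gamma_i^{-1})$ contains the space of $((0,b_i))_i$ with $\sum b_i=0$. The Lagrangians containing that space are $\Lambda_0$, which is not reduced, and the translates $\Lambda_4^*(u(b),1,1,1)$ with $b\in F$. So the remaining terms of \eqref{eq:reduced} add up to
\[
\sum_{(\gamma_i)\in E^\times\backslash(U(F)\backslash G(F))^4}\ \sum_{b\in F}\int_{V(\BA)}e(bQ(x))\prod_{i=1}^4\omega(\gamma_i)\Phi_i(x)\,dx,
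\]
where $a\in E^\times$ acts diagonally by $m(a)$. Apply \eqref{eq:SW1} and move the quotient by $E^\times$ to the sum over $x$, as our hypothesis allows. Finally, $\overline{\omega(\gamma)\Phi}=\omega(\gamma')\overline\Phi$, where $\gamma'$ is the conjugate of $\gamma$ by $\operatorname{diag}(1,-1)$. Hence $(\overline\Phi)^\natural=\overline{\Phi^\natural}$, and the sum equals $\cD(\Phi)$.
\end{proof}

\subsection{Decomposition by height}
Let $Y$ run over $1,2,4,\dots$. Choose smooth functions $\beta_Y(y)\ge0$, supported on $y\asymp Y$ and with uniformly bounded derivatives in $\log y$, whose sum is $1$ for $y\ge c_0$. Put
\[
\cE(g)=\sum_Y\sum_{\gamma\in B(F)\backslash G(F)}\beta_Y(y(\gamma g)),\qquad \eta_Y(g)=\frac1{\cE(g)}\sum_{\gamma\in B(F)\backslash G(F)}\beta_Y(y(\gamma g)).
\]
By reduction theory these sums have boundedly many nonzero terms, and $\cE\ge1$. The $\eta_Y$ form a partition of unity on $[G]$, and $\eta_Y(g)=0$ unless $y(g)\ll Y$. The functions $\eta_Y$ and $1/\cE$ are right invariant under the maximal compact subgroup, and their right derivatives of each order are uniformly bounded.

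Choose $\varsigma\in C_c^\infty(\BA)$ whose translates by $F$ sum to $1$. Unfolding gives $\lambda\Theta(f\eta_Y)=\theta(\Phi_Y)$, where
\begin{equation}\label{eq:PhiY}
\Phi_Y=\lambda\int_0^\infty\!\!\int_{\cC}\int_{\BA}\varsigma(b)\beta_Y(y)\frac{\overline{f(g)}}{\cE(g)}\,\omega(g)\phi\ db\,ds\,\frac{dy}{y^2},\qquad g=u(b)a(y)s.
\end{equation}
By \eqref{eq:SW}, the mean of $\theta(\omega(g)\phi)$ is an Eisenstein series in $g$, which is orthogonal to $f$. So $\psi$ has mean zero, and
\begin{equation}\label{eq:decomp}
\psi=\sum_Y\psi_Y,\qquad\psi_Y=\theta^0(\Phi_Y).
\end{equation}

\subsection{Counting points on lines}
Fix a large compact open subgroup $\Omega$ of $V(\BA_f)$. For $r_\pm>0$ and $R\ge1$, let $\mathfrak B(r_-,r_+,R)$ be the set of $x\in V(\BA)$ with $|x_\pm|\le r_\pm$, $|x'|\le R$ and $x_f\in\Omega$. For a function $P$ on $V(\BA)$, define a seminorm by
\[
\|P\|_{\mathrm{lin}}^4=\int_{[H]}\sum_{l}\Big(\sum_{x\in l\smallsetminus0}|P(h^{-1}x)|\Big)^4dh,
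\]
where $l$ runs over the $E$-lines in $V$.

\begin{lemma}\label{lem:lines}
We have $\|1_{\mathfrak B(r_-,r_+,R)}\|_{\mathrm{lin}}^4\ll R^{C}r_-^\nu r_+^d$.
\end{lemma}

\begin{proof}
We first prove this bound for the mean number of nonzero $x\in V$ in $h\mathfrak B$. We may take $h$ in a fixed compact set. Then $x$ lies in a fixed lattice in $V\otimes_{\mathbb Q}\BR$, and $|x'|\ll R$. The product formula gives
\begin{equation}\label{eq:Liouville}
|x_+|+|x_-|\gg(1+|x'|)^{-C}.
\end{equation}
So for every $T>0$ there are $O(R^CT^{d+\nu})$ such vectors of length $\asymp T$ at $v_0$. Fix one of them. If $r_+/T$ is small, the condition $|(h^{-1}x)_+|\le r_+$ places $ho$ within $O(r_+/T)$ of $z_x$. If $r_-/T$ is small, the condition $|(h^{-1}x)_-|\le r_-$ places $ho$ within $O(r_-/T)$ of the hyperplane $x^\perp$, which has real codimension $\nu$. So in all cases the set of $h$ with $x\in h\mathfrak B$ has measure $\ll\min\{(r_+/T)^d,(r_-/T)^\nu\}$. Sum over dyadic $T\ll\max(r_-,r_+)$, using the first bound if $r_+\le r_-$ and the second otherwise. This proves the claim.

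Suppose that a line has at least $M$ nonzero points in $h\mathfrak B$. Their components at $v_0$ lie in a ball in a real space of dimension $\nu$. By the pigeonhole principle, the line has a nonzero point in $h\mathfrak B(tr_-,tr_+,2R)$ with $t\ll M^{-1/\nu}$. The mean number of such lines is therefore $O(R^Cr_-^\nu r_+^dM^{-n-1})$. Since $n+1>4$, the lemma follows.
\end{proof}

\subsection{Proof of main theorems}
The following two propositions are proved in \S\S\ref{sec:Whittaker}--\ref{sec:points}.

\begin{proposition}\label{prop:pieces}
We have $\lambda^{-\epsilon}\ll\|\psi\|_2\ll\lambda^\epsilon$, and
\begin{align}
\|\psi_Y\|_2^2&\ll\lambda^\epsilon Y^{-1}(1+Y/\lambda^2)^{-A},\label{eq:L2}\\
\|\psi_Y\|_4^4&\ll\lambda^\epsilon Y^{(d-4)/2}.\label{eq:L4}
\end{align}
\end{proposition}

\begin{proposition}\label{prop:points}
For $\lambda^{-1}\le r\le\lambda^{-1/2}$, every unit geodesic segment $\gamma$, and $2\le p\le\infty$,
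\begin{align}
\|\psi\|_\infty&\ll\lambda^{(d-2)/2+\epsilon},\qquad \int_{T_r(\gamma)}|\psi|^2\ll r\lambda^{-1+\epsilon},\label{eq:upper}\\
\|\psi\|_p&\gg\lambda^{(d-2)/2-d/p}.\label{eq:lower}
\end{align}
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:Lp} and \ref{thm:KN}]
By H\"older's inequality and Proposition \ref{prop:pieces},
\[
\|\psi_Y\|_{p_*}\le\|\psi_Y\|_2^{1-4/d}\|\psi_Y\|_4^{4/d}\ll\lambda^\epsilon\,Y^{-\frac{d-4}{2d}}\,Y^{\frac{d-4}{2d}}(1+Y/\lambda^2)^{-1}.
\]
Summing in \eqref{eq:decomp} gives $\|\psi\|_{p_*}\ll\lambda^\epsilon$. This proves the upper bound of Theorem \ref{thm:Lp} for $p\le p_*$, and interpolation with \eqref{eq:upper} proves it for $p\ge p_*$. The lower bound follows from \eqref{eq:lower} and $\|\psi\|_p\gg\|\psi\|_2$.

The upper bound of Theorem \ref{thm:KN} is in \eqref{eq:upper}. By \eqref{eq:lower} there is a point $z$ with $|\psi(z)|\gg\lambda^{(d-2)/2}$. The average of $\psi$ over the sphere of radius $t$ about $z$ is $\psi(z)\varphi_\lambda(t)$. So \eqref{eq:spherical} gives $\int_{B(z,r)}|\psi|^2\gg\lambda^{d-2}\cdot r\lambda^{1-d}=r/\lambda$, and this ball lies in a tube of radius $r$.
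\end{proof}

\section{Whittaker coefficients and the second moment}\label{sec:Whittaker}

\subsection{Whittaker coefficients}
Let $\mathbf m$ be the probability measure $|W_{v_0}(\operatorname{diag}(u,1))|^2du/|u|$ on $\BR$.

\begin{lemma}\label{lem:Kirillov}
We have $\mathbf m([-T,T])\ll T^{1/2}/\lambda$ for $T\ge1$, and $\int u^{2j}d\mathbf m\ll_j\lambda^{4j}$. Moreover $\mathbf m([-C\lambda^2,-c\lambda^2])\gg1$ for suitable $c,C$.
\end{lemma}

\begin{proof}
By Jacquet's integral, $\mathbf m$ is a constant multiple of $|\widehat q(u)|^2du$, where
\[
q(t)=(1+t^2)^{-1/2}\exp(i\vartheta(t)),\qquad \vartheta'(t)=\frac{\pm\kappa-\lambda t}{1+t^2}.
\]
The moment bounds follow from $\|q^{(j)}\|_2\ll\lambda^{2j}$.

For the first claim we may assume $T\le\lambda^2$. Put $M=\lambda T^{-1/2}$, and let $q_1$ be $q$ times a smooth cutoff which is $1$ on $[-M,M]$ and vanishes outside $[-2M,2M]$. Then $\|q-q_1\|_2^2\ll1/M$. On the support of $q_1$ we have $|\vartheta'|\asymp\lambda^2/(1+t^2)$, because $C_0$ is large. Hence $q_1=(q_1/i\vartheta')'+q_2$ with $q_2\ll\lambda^{-2}$, and Plancherel's theorem gives
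\[
\int_{-T}^T|\widehat{q_1}|^2\ll T^2M^3\lambda^{-4}+M\lambda^{-4}\ll1/M.
\]

Finally, $\mathbf m$ is the spectral measure of $U(\BR)$ for a vector of weight $\kappa$. The generator of $U(\BR)$ is half the generator of $\mathrm{SO}(2)$ plus operators that change the weight. So the mean of $\mathbf m$ depends only on $\kappa$, and equals $\int Q|\phi_{v_0}|^2=\kappa/4\pi\le-c\lambda^2$. With the second moment bound, this gives the last claim.
\end{proof}

For $D\in F$ put $W_D(g)=\int_{F\backslash\BA}f(u(b)g)e(-Db)\,db$, and
\[
\alpha(D,Z)^2=\int_{y\asymp Z}\int_{\cC}|W_D(a(y)s)|^2\,ds\,\frac{dy}y .
\]
Here and below, $y\asymp Z$ may be any range in which $y/Z$ lies in a fixed compact subset of $(0,\infty)$.

\begin{lemma}\label{lem:coeff}
The number $\alpha(D,Z)$ vanishes unless $D$ is a nonzero element of a fixed fractional ideal. For $Z>0$ and $Y\ge1$,
\begin{gather}
\alpha(D,Z)^2\ll\lambda^{-1}(1+Z)^{1/2}(1+|D_0|)^{-1/4},\label{eq:a1}\\
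\sum_D\frac{\alpha(D,Y)^2}{(1+Y|D_0|)^{1/2}}\ll\lambda^{-1+\epsilon},\qquad \sum_D\alpha(D,Y)^2\ll\lambda^\epsilon(1+Y/\lambda^2)^{-A}.\label{eq:a2}
\end{gather}
Also $\lambda^{-\epsilon}\ll\|f\|_2\ll\lambda^\epsilon$.
\end{lemma}

\begin{proof}
We use three known facts. First, $\tau$ satisfies the Ramanujan bound with exponent $7/64<1/8$ \cite{BB}. At $v\in S$ this gives $W(\operatorname{diag}(u,1))\ll|u|_v^{3/8}$, with bounded support, for vectors of bounded level and norm \cite[\S3.2]{MV}. Second, the Hecke eigenvalues satisfy $\sum_{\Nm\mathfrak a\le T}|\lambda_\tau(\mathfrak a)|^2/\Nm\mathfrak a\ll(\lambda T)^\epsilon$ \cite{XLi}. Third, $\lambda^{-\epsilon}\ll L(1,\operatorname{Ad}\tau)\ll\lambda^\epsilon$ \cite[Lemma 3]{BH}.

By the first two facts, the finite part of $W_D(a(y)s)$ has the stated support and is bounded by $\mu(\mathfrak a)\Nm\mathfrak a^{-1/2}$, where $\mathfrak a=(D)$ and
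\[
\mu(\mathfrak a)\ll\Nm\mathfrak a^{1/8},\qquad\sum_{\Nm\mathfrak a\le T}\mu(\mathfrak a)^2/\Nm\mathfrak a\ll(\lambda T)^\epsilon.
\]
Each real $v\ne v_0$ contributes $O(|D_v|^{1/2}\exp(-c|D_v|))$. With Lemma \ref{lem:Kirillov} we obtain
\[
\alpha(D,Z)^2\ll\frac{(1+Z|D_0|)^{1/2}}{\lambda}\Big(1+\frac{Z|D_0|}{\lambda^2}\Big)^{-A}\frac{\mu(\mathfrak a)^2}{|D_0|}\exp(-c|D'|).
\]
Since $\Nm\mathfrak a\gg1$, the exponential absorbs any power of $1+|D_0|^{-1}$. Each of these ideals has $O(T^\epsilon)$ generators with all conjugates at most $T$. The bounds \eqref{eq:a1} and \eqref{eq:a2} follow.

The Rankin-Selberg formula gives $\|f_0\|_2^2\asymp L(1,\operatorname{Ad}\tau)$. As $\tau$ is not dihedral, $|f_0|^2$ is orthogonal to all nontrivial quadratic characters of the determinant. It therefore has the same integral over every translate of $[\SL_2]$, and so $\|f\|_2\asymp\|f_0\|_2$.
\end{proof}

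\subsection{The Schwartz function}
The standard bounds for Hermite and Laguerre functions \cite[\S1.5]{Th} give $\ell_N\ll1$, together with $|\ell_N(z)|^2\ll\lambda^{-1}|z|^{1-\nu}$ for $|z|\le c\lambda$ and $\ell_N(z)\ll\exp(-c|z|^2)$ for $|z|\ge C\lambda$. In the remaining range we use $\|\ell_N\|_2=1$. It follows that
\[
\Big(\int_{t\asymp1}|\ell_N(tz)|^2dt\Big)^{1/2}\ll\cL(z):=\lambda^{-1/2}(|z|+\lambda^{-1})^{(1-\nu)/2}(1+|z|/\lambda)^{-A}.
\]
The maximal compact subgroup of $G$ at infinity acts on $\phi$ by a character. Hence
\begin{equation}\label{eq:phi}
\Big(\int_{y\asymp Z}|\omega(a(y)s)\phi(x)|^2\frac{dy}y\Big)^{1/2}\ll Z^{(d+\nu)/4}\cL(Z^{1/2}x_-)\,\mathcal G_Z(x)
\end{equation}
uniformly for $s$ in a fixed compact set of products $m(a)k$, where
\[
\mathcal G_Z(x)=\exp(-cZ|x_+|^2-c|x'|^2)1_\Omega(x_f).
\]

\subsection{The norm of the lift}
Put $k(g)=\langle\omega(g)\phi,\phi\rangle=\prod k_v(g_v)$. This is integrable on $G(\BA)$; the estimate is the same as that for \eqref{eq:matrix} below. Let $\mathsf T=\bigotimes\mathsf T_v$ be the self-adjoint operator $\mathsf Tf_1(g)=\int_{G(\BA)}\overline{k(g')}f_1(gg')\,dg'$. Write $\Theta^0f_1$ for $\Theta f_1$ minus its mean. Integrating \eqref{eq:second} and unfolding gives, for rapidly decreasing $f_1,f_2$,
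\begin{equation}\label{eq:Rallis}
\langle\Theta^0f_1,\Theta^0f_2\rangle=\langle\mathsf Tf_2,f_1\rangle.
\end{equation}

\begin{lemma}\label{lem:T}
The norm of $\mathsf T$ on $L^2([G])$ is $O(\lambda^{-2})$, and $\mathsf Tf=c_ff$ with $c_f\asymp\lambda^{-2}$.
\end{lemma}

\begin{proof}
The factors away from $v_0$ form a fixed bounded operator. At a real $v\ne v_0$, $k_v$ is the lowest weight matrix coefficient of the discrete series generated by $f$, so $\mathsf T_v$ acts on $f$ by the inverse of the formal degree. At $v\in S$ it acts by $\operatorname{vol}(J_v)$. At the other finite places $f$ is a Hecke eigenfunction, and $\mathsf T_v$ acts on it by $1+O(\Nm v^{-2})$. The product of these scalars is $\asymp1$, since $S$ is large.

In an irreducible unitary representation of $\SL_2(\BR)$, the operator $\mathsf T_{v_0}$ is a scalar $\zeta$ times the projection to weight $\kappa$. (For $\nu=2$ it also projects to a fixed character of the center.) We find $\zeta$ by computing the spectral measure of the Casimir operator for $\phi_{v_0}$ in two ways. On the side of $\SL_2(\BR)$ it is $\zeta$ times Plancherel measure.

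On the side of $H$, let $h_r$ be a translation of $\BH$ by distance $r$ along a geodesic through $o$. It is a hyperbolic rotation in $\nu$ real planes, each with one coordinate from $x_+$ and one from $x_-$. In terms of the annihilation operators $\mathsf a,\mathsf b$ of these two coordinates, it acts in each plane by
\[
\exp(r(\mathsf{ab}-\mathsf a^*\mathsf b^*))=\exp(-\mathsf a^*\mathsf b^*\tanh r)\,(\cosh r)^{-\mathsf a^*\mathsf a-\mathsf b^*\mathsf b-1}\exp(\mathsf{ab}\tanh r).
\]
Every $\mathsf a$ kills $\phi_{v_0}$, and the operators $\mathsf b^*\mathsf b$ sum to $2N$ on it. So $\langle h_r\phi_{v_0},\phi_{v_0}\rangle=(\cosh r)^{-2N-\nu}$. Let $I(\mu)$ be the spherical transform of this function. The spectral measure is then a constant times $I(\mu)|\mathbf c(\mu)|^{-2}d\mu$ on the real line, where $\mathbf c$ is the Harish-Chandra function of $\BH$.

Comparing the two measures shows that $\zeta=0$ on the discrete series. On the principal series with eigenvalue $(1+\mu^2)/4$, it shows that up to a constant
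\[
\zeta(\mu)=I(\mu)\cdot\frac{1}{\mathbf c(\mu)\mathbf c(-\mu)\,\mu\tanh(\pi\mu/2)^{\pm1}},
\]
with the plus sign for even $\kappa$. By analytic continuation this also holds on the complementary series, for which $\kappa$ is even and $\mu\in i(0,1)$. The second factor is independent of $N$. By the formula for $\mathbf c$, it is $\asymp\mu^{d-2}$ for $\mu\ge1$ and is bounded on the remaining parameters.

The function $(\cosh r)^{-2N-\nu}$ is a positive bump of width $N^{-1/2}$. Repeated application of $\Delta$ gives $I(\mu)\ll\lambda^{-d}(1+|\mu|/\lambda)^{-A}$. Since $\varphi_\lambda(r)=1+O(\lambda^2r^2)$ and $C_0$ is large, we also have $I(\lambda)\gg\lambda^{-d}$. Thus $\zeta\ll\lambda^{-2}$ always, and $\zeta(\lambda)\asymp\lambda^{-2}$.
\end{proof}

By \eqref{eq:Rallis}, $\|\psi\|_2^2=\lambda^2c_f\|f\|_2^2=\lambda^{o(1)}$. In the same way,
\[
\|\psi_Y\|_2^2\ll\int_{[G]}|f|^2\eta_Y\ll Y^{-1}\sum_D\alpha(D,Y)^2,
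\]
so \eqref{eq:L2} follows from \eqref{eq:a2}.

\section{Bounds for the fourth moment}\label{sec:fourth}

We prove \eqref{eq:L4} by estimating the two terms in \eqref{eq:fourth}.

\subsection{Bound for $\cB(\Phi_Y)$}
Regard $\widetilde\Phi=\omega(a(Y))^{-1}\Phi_Y$ as a function of $(x_+,x',x_f)$ with values in $L^2(\BR^\nu,dx_-)$. We claim that $\lambda^{-\epsilon}Y^{1/2}\widetilde\Phi$ lies in a bounded subset of this vector-valued Schwartz-Bruhat space. The point is that all oscillation at frequency $\lambda$ takes place in $x_-$.

Inserting the Fourier expansion of $f$ in \eqref{eq:PhiY} gives
\[
\Phi_Y(x)=\lambda\int_0^\infty\!\!\int_{\cC}\sum_D\overline{W_D(a(y)s)}\,\widehat\varsigma_{y,s}(Q(x)-D)\,\beta_Y(y)\,\omega(a(y)s)\phi(x)\,ds\,\frac{dy}{y^2},
\]
where $\widehat\varsigma_{y,s}$ is the Fourier transform of $b\mapsto\varsigma(b)/\cE(u(b)a(y)s)$. These functions lie in a bounded subset of $\cS(\BA)$. So the support and level of $\widetilde\Phi$ in $x_f$ are fixed. Let $\partial$ be any differential operator in $(x_+,x')$ with polynomial coefficients. By Cauchy-Schwarz in $D$ and in $(y,s)$,
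\[
|\partial\widetilde\Phi(x)|^2\ll\lambda^2Y^{-2}\cL(x_-)^2\sum_D\alpha(D,Y)^2\big(1+\big|D_0+|x_-|^2/Y\big|\big)^{-2}.
\]
Here the Gaussian factors have absorbed all powers of $|x_+|$ and $|x'|$. We have $\cL(z)^2|z|^{\nu-1}\ll\lambda^{-1}$ and
\[
\int_0^\infty(1+|D_0+t^2/Y|)^{-2}dt\ll Y^{1/2}(1+|D_0|)^{-1/2}\le Y(1+Y|D_0|)^{-1/2}.
\]
So \eqref{eq:a2} gives $\int|\partial\widetilde\Phi|^2dx_-\ll\lambda^\epsilon/Y$, which proves the claim.

Write $g\in G_2(\BA)$ in a Cartan decomposition as $k_1(m(a_1),m(a_2))k_2$. Put
\[
\|g\|=\prod_{i=1,2}\prod_w\max(|a_i|_w,|a_i|_w^{-1}),
\]
where $w$ runs over the places of $E$. If each of $\Psi,\Psi'$ is a tensor product of two copies of $\widetilde\Phi$ or its conjugate, then
\begin{equation}\label{eq:matrix}
\langle\omega(g)\Psi,\Psi'\rangle\ll\lambda^\epsilon Y^{-2}\|g\|^{-n/2}.
\end{equation}
Indeed, $\omega(g)$ is the tensor product of a unitary operator in the $x_-$ variables and a Weil operator in the others. The elements $k_1,k_2$ therefore preserve boundedness in the vector-valued Schwartz-Bruhat space. The middle element acts by unitary dilations, on at least $n$ coordinates over $E_w$ for each $i$ and $w$. Cauchy-Schwarz in the $x_-$ variables, followed by integration in the others, gives \eqref{eq:matrix}.

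The density of Haar measure in the Cartan decomposition is bounded by $\|g\|^{4+\epsilon}$. As $n>10$, the function $\|g\|^{-n/2}$ is integrable. It changes by a bounded factor under translation by a compact set. Put $a_Y=(a(Y),a(Y))$. If $\gamma\in G_2(F)$ and $a_Y^{-1}\gamma a_Y$ lies in a fixed compact set, then four entries of $\gamma$ are $O(Y)$ at $v_0$, and all other components of its entries are bounded. There are $O(Y^8)$ such $\gamma$. Comparing the sum with the integral gives $\sum_\gamma\|a_Y^{-1}\gamma a_Y\|^{-n/2}\ll Y^8$. By \eqref{eq:matrix} and \eqref{eq:dim},
\begin{equation}\label{eq:B}
\cB(\Phi_Y)\ll\lambda^\epsilon Y^6\le\lambda^\epsilon Y^{(d-4)/2}.
\end{equation}

\subsection{Bound for $\cD(\Phi_Y)$}
Let $W_D^Y$ be the $D$-th Fourier coefficient of $f\eta_Y$. For $Q(x)\in F$, unfolding gives
\[
\Phi_Y^\natural(x)=\lambda\int_{U(F)\backslash G(\BA)}\overline{f(g)}\eta_Y(g)\,\omega(g)\phi(x)\,dg=\sum_{a\in E^\times}\sum_ZP_Z(ax),
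\]
where $Z$ runs over the integral powers of $2$ with $Z\ll Y$, and
\[
P_Z(x)=\lambda\int_Z^{2Z}\!\!\int_{\cC}\overline{W^Y_{Q(x)}(a(y)s)}\,\omega(a(y)s)\phi(x)\,ds\,\frac{dy}{y^2}.
\]
Hence $\cD(\Phi_Y)^{1/4}\le\sum_Z\|P_Z\|_{\mathrm{lin}}$.

The Fourier coefficients $\widehat\eta(\xi)$ of $b\mapsto\eta_Y(u(b)a(y)s)$ are supported on a fixed fractional ideal. Since the derivatives of $\eta_Y$ are bounded, Parseval's identity gives $\sum_\xi|\widehat\eta(\xi)|^2(1+y|\xi_0|+|\xi'|)^A\ll1$. Put $z=\min(Z,1)$. By Cauchy-Schwarz and \eqref{eq:a1},
\begin{equation}\label{eq:WY}
\int_Z^{2Z}\!\!\int_{\cC}|W_D^Y|^2\,ds\,\frac{dy}y\ll\sum_\xi\frac{\alpha(D-\xi,Z)^2}{(1+z|\xi_0|+|\xi'|)^A}\ll\frac{(1+Z)^{1/2}}{\lambda z\,(1+z|D_0|)^{1/4}}.
\end{equation}
We combine this with \eqref{eq:phi} and $Q(x)_0=|x_+|^2-|x_-|^2$. Writing $t=Z^{1/2}|x_-|+\lambda^{-1}$, we get
\[
P_Z(x)\ll t^{(1-\nu)/2}(1+t/\lambda)^{-A}\,\mathcal G_Z(x)\times
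\begin{cases}
Z^{(d+\nu-3)/4}(1+tZ^{-1/2})^{-1/4},&Z\ge1,\\
Z^{(d+\nu-6)/4}(1+t)^{-1/4},&Z\le1.
\end{cases}
\]

Divide $t$ into dyadic ranges and apply Lemma \ref{lem:lines} with $r_-\asymp tZ^{-1/2}$ and $r_+=RZ^{-1/2}$. Here $R\ge1$ is dyadic, and the Gaussian $\mathcal G_Z$ makes the sum over $R$ converge. Apart from the rapidly decaying factor in $t/\lambda$, the fourth power of the seminorm of one range is
\[
\ll\begin{cases}
Z^{(d+\nu-6)/2}\,t^{2-\nu}(1+tZ^{-1/2})^{-1}\le Z^{(d-4)/2},&Z\ge1,\\
Z^{(d+\nu-12)/2}\,t^{2-\nu}(1+t)^{-1}\le Z^{(d+\nu-12)/2},&Z\le1.
\end{cases}
\]
There are $O(\log\lambda)$ ranges with $t\le\lambda$. Summing over $t$ and over $Z\ll Y$ gives
\begin{equation}\label{eq:D}
\cD(\Phi_Y)\ll(\log\lambda)^4\,Y^{(d-4)/2}.
\end{equation}
The same computation with $\sup|f|$ in place of $W^Y_D$ gives a finite bound, which verifies the hypothesis of Proposition \ref{prop:moment}. Now \eqref{eq:L4} follows from \eqref{eq:B} and \eqref{eq:D}, and Proposition \ref{prop:pieces} is proved.

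\section{Bounds near rational points}\label{sec:points}

It remains to prove Proposition \ref{prop:points}. We take $h$ in a fixed compact subset of $H(\BA)$, and write $\lesssim$ for an inequality up to a factor $O(\lambda^{C\epsilon})$.

\subsection{A pointwise bound}
Call a nonzero $x\in V$ \emph{relevant} to $h$ if $h^{-1}x\in\mathfrak B(\lambda^{3/4+\epsilon},\lambda^{-1/4+\epsilon},\lambda^\epsilon)$. By \eqref{eq:Liouville}, such a vector is negative at $v_0$, and $R_x=|Q(x)_0|^{1/2}$ satisfies
\[
R_x\asymp|(h^{-1}x)_-|,\qquad1\lesssim R_x\lesssim\lambda^{3/4}.
\]
A lattice has $O(1)$ points in a unit box. So for given $h$, the number of relevant $x$ with $R_x\asymp R$ is $\lesssim R^\nu$.

\begin{lemma}\label{lem:pointwise}
We have
\[
|\psi(h)|\lesssim\lambda^{(d-4)/4}+\sum_{x\text{ relevant}}\Big(\frac{\lambda}{R_x}\Big)^{(d-2)/2}\big(1+\lambda\dist(ho,z_x)\big)^{-(d-1)/2}.
\]
\end{lemma}

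\begin{proof}
Split the integral defining $\psi$ at height $\lambda^{1/2}$. For $c_0\le y(g)\le\lambda^{1/2}$, the bounds for $\ell_N$ and a count of lattice points give $\theta(\omega(g)\phi)\ll y^{(d+\nu)/4}(\lambda y^{-1/2})^\nu$. The lower part of the integral is therefore $\lesssim\lambda^{1+\nu+(d-\nu)/8}$, which is at most $\lambda^{(d-4)/4}$ by \eqref{eq:dim}.

The region $y\ge\lambda^{1/2}$ of $B(F)\backslash G(\BA)$ injects into $[G]$. So the upper part equals $\sum_{x\ne0}P(h^{-1}x;\lambda^{1/2})$, where
\[
P(x;Y)=\lambda\int_Y^\infty\!\!\int_{\cC}\overline{W_{Q(x)}(a(y)s)}\,\omega(a(y)s)\phi(x)\,ds\,\frac{dy}{y^2}.
\]
By \eqref{eq:a1} and \eqref{eq:phi}, the range $y\asymp Z$ contributes
\begin{equation}\label{eq:dyadic}
\ll\lambda^{1/2}Z^{(d+\nu-4)/4}(1+Z)^{1/4}\cL(Z^{1/2}x_-)\,\mathcal G_Z(x).
\end{equation}
With \eqref{eq:Liouville}, this shows that the range $y\ge\lambda^{3}$ and the vectors that are not relevant contribute $O(\lambda^{-A})$ in total.

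For relevant $x$ we extend the integral down to $y=0$. By \eqref{eq:dyadic} this changes each term by $\lesssim\lambda^{(d-2)/8}$. There are $\lesssim\lambda^{3\nu/4}$ terms, so the total change is $\lesssim\lambda^{(d-4)/4}$.

As a function of $h_{v_0}$, the completed integral $P(h^{-1}x;0)$ is radial about $z_x$. Its factor at $v_0$ is an integral over $U(\BR)\backslash\SL_2(\BR)$, which converges absolutely for all smooth vectors and defines an invariant pairing between $\tau_{v_0}$ and $\omega$. We may therefore move the Casimir operator onto the Whittaker function. So $P(h^{-1}x;0)$ is a Laplace eigenfunction with parameter $\lambda$, and it equals $\varphi_\lambda(\dist(ho,z_x))$ times its value at $z_x$. At that point $x_+=0$ and $|x_-|=R_x$, and summing \eqref{eq:dyadic} over dyadic $Z$ bounds the value by $\lesssim(\lambda/R_x)^{(d-2)/2}$. The lemma now follows from \eqref{eq:spherical}.
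\end{proof}

\subsection{Proof of \eqref{eq:upper}}
Since $(d-2)/2>\nu$, summing Lemma \ref{lem:pointwise} over dyadic ranges of $R_x$ gives $\|\psi\|_\infty\lesssim\lambda^{(d-2)/2}$.

Let $T=T_r(\gamma)$, lifted to $\BH$. The square of the first term of the lemma has integral $\ll\lambda^{(d-4)/2}r^{d-1}\le r/\lambda$ over $T$. For every point $z$ we have $\int_T\dist(\cdot,z)^{1-d}\ll r$. So a term with $R_x\asymp R$ has $L^2(T)$ norm $\ll R^{-(d-2)/2}(r/\lambda)^{1/2}$.

If such an $x$ is relevant to some point of $T$, then at $v_0$ it lies within $O(1+R\lambda^{-1/2})$ of the cone over $\gamma$. This cone has real dimension $\nu+1$ and codimension $d-1$. The number of these $x$ is therefore $\lesssim R^{\nu+1}(1+R\lambda^{-1/2})^{d-1}$. By the triangle inequality, it suffices to show that
\[
R^{\nu+2-d/2}(1+R\lambda^{-1/2})^{d-1}\lesssim1\qquad\text{for }1\lesssim R\lesssim\lambda^{3/4}.
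\]
The logarithm of the left side is convex in $\log R$, so we need only check the endpoints. At $R=\lambda^{3/4}$ it is $\ll\lambda^{(6\nu+10-d)/8}$, which is bounded by \eqref{eq:dim}. This proves \eqref{eq:upper}.

\subsection{Proof of \eqref{eq:lower}}
Take $f_2=f$ in \eqref{eq:Rallis} and let $f_1$ vary. This gives $\langle\theta(\omega(g)\phi),\psi\rangle=\lambda c_ff(g)$. Taking the Fourier coefficient at $D^*$, we find
\begin{equation}\label{eq:period}
\lambda c_fW_{D^*}(a(y))=\int_{[H]}\overline{\psi(h)}\sum_{Q(x)=D^*}\omega(a(y))\phi(h^{-1}x)\,dh.
\end{equation}
The finite part of $W_{D^*}(a(y))$ is $1$. The factors at real $v\ne v_0$ are fixed and nonzero, since $W_v$ has positive lowest weight and $D^*_v>0$. As $D^*_0<0$, Lemma \ref{lem:Kirillov} shows that $W_{D^*}(a(y))$ has norm $\gg1$ in $L^2(dy/y)$ on a suitable range $y\asymp\lambda^2$.

Take this norm on both sides of \eqref{eq:period}. On the right we have $|(h^{-1}x)_-|\gg1$, so the factor $\cL$ in \eqref{eq:phi} is $O(\lambda^{-\nu/2})$. By Lemma \ref{lem:T},
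\[
\lambda^{-1}\ll\lambda^{d/2}\int_{[H]}|\psi(h)|\sum_{Q(x)=D^*}\mathcal G_{\lambda^2}(h^{-1}x)\,dh.
\]
Here $|(h^{-1}x)_+|=|D_0^*|^{1/2}\sinh\dist(ho,z_x)$, and the points $z_x$ that occur form a fixed discrete set. So the inner sum consists of Gaussian bumps of width $1/\lambda$ at finitely many points of $X$, and its $L^{p'}$ norm is $O(\lambda^{-d+d/p})$. H\"older's inequality gives $\|\psi\|_p\gg\lambda^{(d-2)/2-d/p}$. This completes the proof of Proposition \ref{prop:points}.

\end{document}
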